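\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\title[Rates of rank stability]{On the rate of rank stability for commutative algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem*{NaC}{Notation and Convention}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\edim}{edim}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cO}{\mathcal{O}}
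\newcommand{\cK}{\mathcal{K}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Step}[2]{\smallskip\noindent\textsc{Step #1} (#2).}

\begin{document}

\begin{abstract}
We determine the affine varieties whose equations are polynomially stable
in the rank metric: they are exactly those of dimension at most two with
isolated singularities. For all other varieties the rate of stability is at
best logarithmic. We also classify the linearly stable algebras among all
finitely generated commutative algebras, reduced or not, and show that no
rate lies strictly between $\eps$ and $\eps^{1/3}$. The ground field is
algebraically closed of characteristic zero.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A system of matrix equations is called stable if every approximate solution
is close to an exact one, uniformly in the size of the matrices. For the
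operator norm, the basic results on commuting matrices are due to Voiculescu
\cite{Voi83} and Lin \cite{Lin97}. For the rank metric, which underlies the
theory of linear sofic groups and algebras \cite{AP17}, the problem is purely
algebraic. Let
\[
\Lambda=k\langle X_1,\dots,X_m\rangle/(f_1,\dots,f_{m'})
\]
be a finitely presented algebra. For a tuple $A=(A_1,\dots,A_m)$ of
$n\times n$ matrices, put
\[
\df(A):=\sum_j\rk f_j(A),\qquad \dist(A):=\min_B\sum_i\rk(A_i-B_i),
\]
where $B$ runs over the exact solutions of the same size. The
\emph{stability rate} of $\Lambda$ is
\begin{equation}\label{eq:rate}
\rho_\Lambda(\eps):=\sup\{\dist(A)/n \colon n\geq1,\ \df(A)\leq\eps n\}.
\end{equation}
The algebra is \emph{rank stable} if $\rho_\Lambda(\eps)\to0$ as $\eps\to0$
\cite{BBG24}. It is \emph{polynomially stable} if
$\rho_\Lambda(\eps)=O(\eps^\theta)$ for some $\theta>0$, and
\emph{linearly stable} if one can take $\theta=1$. Thus polynomial stability
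is a \L ojasiewicz inequality whose constants do not depend on $n$.

For permutations with the Hamming metric, the corresponding question has a
uniform answer in the commutative case: every finitely generated abelian
group is stable \cite{AP15}, and even polynomially stable \cite{BM21}. Here
we ask which commutative algebras are polynomially or linearly stable in the
rank metric. The answer depends on both the dimension and the singularities
of $\Spec\Lambda$. Let $k$ be algebraically closed of characteristic zero.
Our main theorem settles the question for varieties.

\begin{thm}[Theorems \ref{thm:upper} and \ref{thm:log}]\label{thm:main}
Let $\Lambda\neq0$ be a reduced finitely generated commutative $k$-algebra,
and let $X=\Spec\Lambda$.
\begin{enumerate}
\item If $\dim X\leq2$ and the singular locus of $X$ is finite, then
$\Lambda$ is polynomially stable.
\item In every other case there is $c>0$ such that
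\[
\rho_\Lambda(\eps)\geq\frac{c}{\log(1/\eps)}
\]
for all sufficiently small $\eps>0$.
\end{enumerate}
\end{thm}

The isolated singularities in (1) are arbitrary; $X$ need not be normal,
irreducible or Cohen--Macaulay. By contrast, an ordinary double curve on a
surface already rules out every polynomial rate.

For linear stability we need no reducedness assumption, and there is a gap
in the possible rates.

\begin{thm}[Theorems \ref{thm:upper} and \ref{thm:gap}]\label{thm:linear}
Let $\Lambda\neq0$ be a finitely generated commutative $k$-algebra. Then
$\Lambda$ is linearly stable if and only if $\dim\Lambda\leq1$ and
$\Lambda_\fp$ is a principal ideal ring for every non-maximal prime $\fp$.
If $\Lambda$ is not linearly stable, then there is $c>0$ with
$\rho_\Lambda(\eps)\geq c\,\eps^{1/3}$ for all sufficiently small $\eps>0$.
\end{thm}

The proof of Theorem \ref{thm:main} also decides polynomial stability for
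non-reduced algebras, apart from two types of curve components, of
multiplicity three and four (Definition \ref{def:exc}). We leave those open.
We do not determine the best exponent in Theorem \ref{thm:main} (1), nor
which of the algebras in (2) are rank stable at a slower rate.

\subsection{Idea of proof}
An approximate representation of a surface splits, up to a small error, into
a sum of points and a part killed by a polynomial of moderate degree. The
second part is the space of sections of a module on a possibly non-reduced
curve. Its torsion can be large and wild, so we make no attempt to decompose
it. Instead we add a few generators and relations to the module, chosen so
that the result is finite dimensional. This is possible because the generic
local rings of the curve are principal ideal rings.

The lower bounds use the fact that an exact representation decomposes
according to its support. For example, if $uv=vu=0$, then $\ker u/\im v$ and
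$\ker v/\im u$ have the same length at each point. We construct approximate
representations with bounded defect in which these spaces have dimension $N$
and sit at two different points. Along a singular curve this can be done in
total dimension $O(N\log N)$.

\subsection{Relation with earlier work}
Elek and Grabowski \cite{EG21} proved that complex matrices which almost
commute in the rank metric are close to commuting ones, provided that each
of them is unitary or self-adjoint. Our matrices are arbitrary, and their
nilpotent parts are the main difficulty. Bauer, Blachar and Greenfeld
\cite{BBG24} developed rank stability for general algebras, and proved it
for finite dimensional associative algebras. The quantitative question that
we study is the counterpart of the one answered for permutations by Becker
and Mosheiff \cite{BM21}. We know of no earlier classification of
commutative algebras by their stability rate.

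Several ingredients are classical. Lemma \ref{lem:flanders} rests on an
observation of Flanders \cite{Fla62}. Section \ref{sec:curve} uses lattices
and residues in the manner of Tate \cite{Tat68}, together with a quantitative
form of purity for modules \cite{War69}. The modules in Section
\ref{sec:log} are modelled on the string modules of Gelfand and Ponomarev
\cite{GP68}, and the obstruction there is a version of the Herbrand quotient.

\subsection{Plan of the paper}
Section \ref{sec:pre} collects elementary facts on approximate
representations. Section \ref{sec:curve} treats modules on curves. In Section
\ref{sec:surf} we deduce the upper bounds in both theorems. The lower bounds
in Theorems \ref{thm:main} and \ref{thm:linear} are proved in Sections
\ref{sec:log} and \ref{sec:gap}, respectively.

\begin{NaC}
The field $k$ is algebraically closed of characteristic zero, and
$\Lambda\neq0$ is a finitely generated commutative $k$-algebra.
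\begin{itemize}
\item $x_i\in\Lambda$ is the image of $X_i$. A \emph{linear form} is a
$k$-linear combination of the generators.
\item $\Lambda_t$ is the span of the monomials of degree at most $t$.
\item $\edim$ is the embedding dimension of a local ring.
\item $F[q]$ is the kernel of multiplication by $q$ on a module $F$.
\item Implied constants may depend on $\Lambda$ and on fixed auxiliary
choices, but not on the matrices.
\end{itemize}
\end{NaC}

\section{Preliminaries}\label{sec:pre}

\subsection{Approximate representations}
A \emph{tuple} is a finite dimensional space $V$ with endomorphisms
$A_1,\dots,A_m$. For a fixed noncommutative polynomial $f$ we have
$\rk(f(A)-f(B))=O(\sum_i\rk(A_i-B_i))$, and if $f$ vanishes in $\Lambda$,
then $\rk f(A)=O(\df A)$. Hence a fixed element of $\Lambda$ defines an
operator on $V$ up to rank $O(\df A)$, and tuples can be pulled back along
algebra homomorphisms. In particular, the rates $\rho,\rho'$ of two
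presentations of $\Lambda$ satisfy $\rho'(\eps)\leq c\rho(c\eps)+c\eps$ for
some $c$. So our statements do not depend on the presentation.

\begin{defin}
A linear map $\phi\colon(V,A)\to(V',A')$ is an \emph{$N$-equivalence} if
$\dim\ker\phi$, $\dim\operatorname{coker}\phi$ and all
$\rk(\phi A_i-A_i'\phi)$ are at most $N$.
\end{defin}

\begin{lem}\label{lem:equiv}
A composite of two $N$-equivalences is a $2N$-equivalence. If there is an
$N$-equivalence $V\to V'$, there is an $O(N)$-equivalence $V'\to V$. If
moreover $V'$ is a $\Lambda$-module, then $\dist(A)=O(N)$.
\end{lem}
\begin{proof}
The first claim is clear. For the second, take $\psi$ such that $\psi\phi-1$
and $\phi\psi-1$ have rank at most $N$. For the last, recall that simple
$\Lambda$-modules have dimension one. Passing to a submodule of $V'$, or
adding simple modules, we may assume that $\dim V'=\dim V$. Now change $\phi$
by rank $O(N)$ to make it invertible, and transport the module structure.
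\end{proof}

\subsection{The degree filtration}
Take as relations $f_j$ the commutators of the generators, together with
lifts of polynomial relations whose leading forms generate the ideal of all
leading forms. Then a noncommutative polynomial of degree at most $t$ which
vanishes in $\Lambda$ is a combination of products $w f_jw'$ of degree at
most $t$, where $w,w'$ are words.

For a tuple $(V,A)$ of defect $r$, let $S_t\subset V$ be the common kernel of
$f(A)$ for all such polynomials $f$ of degree at most $t$. Then $\lambda v$
is well defined for $\lambda\in\Lambda_t$ and $v\in S_t$. We have
$\Lambda_sS_{t+s}\subset S_t$, and these multiplications are associative as
long as the total degree is allowed. Moreover,
\begin{equation}\label{eq:next}
S_{t+1}=\{v\in S_t\colon f_j(A)(\lambda v)=0
\text{ for all }j\text{ and }\lambda\in\Lambda_{t+1-\deg f_j}\}.
\end{equation}
Thus $\dim S_t/S_{t+1}\leq r\dim\Lambda_t$. Since $S_0=V$, we get
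\begin{equation}\label{eq:codim}
\codim S_t\leq r\,t^{O(1)}\qquad(t\geq2).
\end{equation}

\subsection{A result on spaces of linear maps}
\begin{lem}\label{lem:flanders}
Let $P\times U\to V$ be a bilinear map of finite dimensional spaces, written
as a product, and let $a$ be an integer with $a\dim P>\dim V$. Then there are
$u_1,\dots,u_a\in U$ and $0\neq g\in P$ such that $gU\subset\sum_iPu_i$.
\end{lem}
\begin{proof}
Choose the $u_i$ successively so that $N_i:=\sum_{l\leq i}Pu_l$ is as large
as possible. For some $i$ we have $\dim N_i/N_{i-1}<\dim P$, so the map
$P\to V/N_{i-1}$ defined by $u_i$ kills some $g\neq0$. This map has maximal
rank among the maps defined by elements of $U$. In a linear space of linear
maps over an infinite field, every member sends the kernel of a member of
maximal rank into its image, as one sees by differentiating the minors that
vanish identically. Hence $gU\subset N_i$.
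\end{proof}

\section{Rank stability on curves}\label{sec:curve}

\subsection{Statement of the theorem}
Let $\Gamma$ be a quotient of $\Lambda$ which is finite over $k[x]$ for a
linear form $x$. Put
\[
z:=1/x,\qquad\fo:=k[[z]],\qquad\bK:=k((z)),\qquad R:=k[x,y].
\]
A polynomial in $R$ of total degree $e$ is called \emph{monic} if the
coefficient of $y^e$ is $1$. Its factors can then be taken monic too.

For a finitely generated $k[x]$-module $F$, put
$F_\infty:=F\otimes_{k[x]}\bK$, and write $f_\infty$ for the image of
$f\in F$. For an $\fo$-lattice $L\subset F_\infty$, the space
\[
H^0(F,L):=\{f\in F\colon f_\infty\in L\}
\]
is finite dimensional. Suppose that $F$ is a $\Gamma$-module and that
$x_iL\subset x^DL$ for all $i$. Then $x_i$ maps $H^0(F,z^DL)$ to $H^0(F,L)$.
We make $H^0(F,L)$ a tuple by extending these maps arbitrarily. The subspace
$H^0(F,z^DL)$ has codimension at most $D\dim_\bK F_\infty$. So a map between
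two such spaces, induced by a $\Gamma$-linear map respecting the lattices,
commutes with the generators up to this rank.

\begin{defin}\label{def:model}
A \emph{plane model of size $M\geq2$} for $\Gamma$ consists of a linear form
$y$, a monic $C\in R$ and $0\neq h\in k[x]$ with the following properties.
\begin{enumerate}
\item The map $R\to\Gamma$ induces
$k(x)[y]/(C)\cong\Gamma\otimes_{k[x]}k(x)$.
\item We have $hC=0$ in $\Gamma$, and $h\Gamma\subset\im R$.
\item The numbers $\deg C$, $\deg h$ and $\dim_k(\Gamma/\im R)$ are at
most $M$.
\item In $\Gamma\otimes k(x)$ we have $x_i=\sum_{l<\deg C}a_{il}y^l$ with
$a_{il}\in x^M\fo$.
\end{enumerate}
\end{defin}

\begin{thm}\label{thm:curve}
Suppose that $\Gamma$ has a plane model of size $M$. Let $F$ be a finitely
generated $\Gamma$-module, and $L\subset F_\infty$ a lattice such that
$x_iL\subset xL$ for all $i$ and $H^0(F,L)$ generates $F$. Put
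$d:=\dim_\bK F_\infty$. Then $H^0(F,L)$ is $M^{O(1)}d$-equivalent to a finite
dimensional $\Gamma$-module.
\end{thm}

The point is that the bound does not involve the torsion of $F$.

\subsection{Duality at infinity}
Put $w:=zy$. For a monic irreducible $p\in R$ of degree $e$, let
$\cO_p:=\fo[w,p]\subset\bK[y]$.

\begin{lem}\label{lem:dual}
Let $j\geq1$, and let $\overline R$ and $\overline\cO$ be the images of $R$
and $\cO_p$ in $\mathcal A:=\bK[y]/(p^j)$.
\begin{enumerate}
\item The $y^bp^i$ with $0\leq b<e$, $0\leq i<j$ form a $k[x]$-basis of
$\overline R$, and the $w^bp^i$ form an $\fo$-basis of $\overline\cO$. In
particular, $\overline R\cap z\overline\cO=0$ and
$\overline R+x^e\overline\cO=\mathcal A$.
\item For $a\in\mathcal A$, let $\langle a\rangle\in k$ be the constant term
of the coefficient of $w^{e-1}p^{j-1}$. Every $k$-linear functional on
$\mathcal A$ vanishing on a lattice is $\langle a\,\cdot\rangle$ for a unique
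$a$. The annihilator of $\overline\cO$ is $z\overline\cO$.
\item The resulting map $\mathcal A\to\operatorname{Hom}_k(\overline R,k)$
has kernel $z^{e-2}\overline R$, and its restriction to $\overline\cO$ is
surjective.
\end{enumerate}
\end{lem}
\begin{proof}
The polynomial $\widetilde p:=z^ep\in k[z,w]$ is monic in $w$, and
\[
\overline R=\frac{(k[x][\pi]/\pi^j)[y]}{(p-\pi)},\qquad
\overline\cO=\frac{(\fo[\pi]/\pi^j)[w]}{(\widetilde p-z^e\pi)}.
\]
Each ring is obtained by twice adjoining a root of a monic polynomial. This
gives (1), and shows that the top coefficient defines a perfect pairing over
$k[x]$, respectively over $\fo$. The coefficient of $w^{e-1}p^{j-1}$ is
$x^{e-1}$ times that of $y^{e-1}p^{j-1}$. So the remaining claims reduce to
the constant term pairing on $\bK$. There the annihilators of $\fo$ and
$k[x]$ are $z\fo$ and $xk[x]$, and $\bK\to\operatorname{Hom}_k(k[x],k)$ is
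onto. Finally, $z^{e-2}\overline R+\overline\cO=\mathcal A$ by (1).
\end{proof}

\subsection{Proof of Theorem \ref{thm:curve}}
Write $C=\prod p^{\nu_p}$, and let $F_\infty=\bigoplus E_p$ be the primary
decomposition, with projections $\pi_p$. When $p$ is fixed, $e$ denotes its
degree. Taking a resultant in $w$ shows that $z^{M^2}\pi_p$ is given by an
element of $\fo[w]$. Hence the $\cO_p$-lattices $L_p:=x^{2M}\cO_p\pi_pL$
satisfy
\begin{equation}\label{eq:Lp}
L\subset\bigoplus_pL_p\subset x^{3M+M^2}L.
\end{equation}
For $u\in H^0(F,L)$, the element $h(C/p^{\nu_p})u$ is killed by $p^{\nu_p}$
and its image lies in $L_p$. These images generate $E_p$ over $\bK[y]$.

\Step{1}{A filtration of $E_p$}
We define $\bK[y]$-submodules $0=\Phi_0\subset\Phi_1\subset\cdots\subset
\Phi_{\nu_p}$ of $E_p$. To obtain $\Phi_j$, start from $\Psi=\Phi_{j-1}$. As
long as there is $f\in F[p^j]$ with $f_\infty\in(L_p+\Psi)\setminus\Psi$,
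replace $\Psi$ by $\Psi+\bK[y]f_\infty$. We claim the following.
\begin{enumerate}
\item[(a)] If $f\in F[p^j]$ and $f_\infty\in L_p+\Phi_j$, then
$f_\infty\in\Phi_j$.
\item[(b)] We have $p\Phi_j\subset\Phi_{j-1}$ and $\Phi_{\nu_p}=E_p$.
\item[(c)] Every element of $\Phi_j$ is congruent modulo
$x^e(L_p\cap\Phi_j)$ to $f_\infty$ for some $f\in F[p^j]$.
\end{enumerate}
Property (a) is the stopping condition, and it gives $\Phi_{\nu_p}=E_p$. We
prove the rest by induction on the number of replacements. Suppose that
$p\Psi\subset\Phi_{j-1}$ and that $f$ is the next element adjoined. Then
$pf\in F[p^{j-1}]$ has image in $L_p+\Phi_{j-1}$, hence in $\Phi_{j-1}$ by
(a). For (c), write $f_\infty\equiv l$ modulo $\Psi$ with $l\in L_p$. Lemma
\ref{lem:dual} (1) gives $\bK[y]f_\infty\subset Rf_\infty+x^e\cO_pl+\Psi$,
as required.

The $\Phi_j$ are defined over $k(x)$, and $k(x)[y]/(p)$ is a field. So
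$\Phi_j/\Phi_{j-1}$ is free over $\bK[y]/(p)$. Let $N_j$ be the image of
$L_p\cap\Phi_j$ in it. By (c) and Nakayama's lemma, $N_j$ is generated by
the elements of $L_p\cap\Phi_j$ of the form $z^{e+1}f_\infty$ with
$f\in F[p^j]$.

Let $\widetilde\cO$ be the integral closure of $\fo$ in $\bK[y]/(p)$. It is a
product of discrete valuation rings with residue field $k$. Thus general
$k$-linear combinations of these generators form a basis of
$\widetilde\cO N_j$. The discriminant of $\widetilde p$ is a non-zero
polynomial in $z$ of degree at most $e^2$, so
$z^{e^2}\widetilde\cO\subset\fo[w]$. We have therefore found elements
$v_\alpha\in F[p^j]$, for $\alpha$ in an index set $I_{p,j}$, whose images
form a basis of $\Phi_j/\Phi_{j-1}$ and satisfy
$z^{e+1}v_{\alpha,\infty}\in L_p\cap\Phi_j$ and
\begin{equation}\label{eq:cond}
z^{e^2}(L_p\cap\Phi_j)\subset
\sum_{\alpha\in I_{p,j}}\cO_pz^{e+1}v_{\alpha,\infty}+(L_p\cap\Phi_{j-1}).
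\end{equation}
We call $j$ the \emph{level} of $\alpha$. There are at most $d$ indices in
total.

\Step{2}{A presentation of $F_\infty$}
Put
\[
G_p:=\bigoplus_j\bigoplus_{\alpha\in I_{p,j}}(R/p^j)s_\alpha,\qquad
G:=\bigoplus_pG_p,
\]
and define $\sigma\colon G\to F$ by $s_\alpha\mapsto v_\alpha$. The induced
map $\sigma\colon G_\infty\to F_\infty$ is surjective, and
$\dim G_\infty\leq Md$. For $\alpha\in I_{p,j}$ set
\[
t_\alpha:=z^{M+e+1+(j-1)e^2}s_\alpha,\qquad
L_G:=\bigoplus_\alpha\cO_pt_\alpha,\qquad L^*:=\sigma(L_G).
\]
By \eqref{eq:cond} and induction, $z^{M+je^2}(L_p\cap\Phi_j)$ lies in the
$\cO_p$-span of the $\sigma(t_\beta)$ of level at most $j$. In particular,
\begin{equation}\label{eq:Lstar}
z^{M+M^2}\bigoplus_pL_p\subset L^*\subset z^M\bigoplus_pL_p.
\end{equation}
By (b), we also find for each $\alpha\in I_{p,j}$ an element
\[
\kappa_\alpha=pt_\alpha-\sum_{i<j}\sum_{\beta\in I_{p,i}}
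g_{\alpha\beta}t_\beta\qquad(g_{\alpha\beta}\in\cO_p)
\]
of $\cK:=\ker(G_\infty\to F_\infty)$. It is killed by $q_\alpha:=p^{j-1}$.

The elements $w^bt_\alpha$ and $w^bp^i\kappa_\alpha$, with $b<e$ and $i<j-1$,
form an $\fo$-basis of $L_G$, since the change of basis is unitriangular with
respect to the level. The $w^bt_\alpha$ map to a $\bK$-basis of $F_\infty$.
It follows that
\[
\cK=\bigoplus_\alpha(\bK[y]/q_\alpha)\kappa_\alpha,\qquad
L_\cK:=\cK\cap L_G=\bigoplus_\alpha\cO_p\kappa_\alpha,
\]
where only indices of level at least two contribute.

\Step{3}{Purity}
Consider the module
\[
\cX:=\{(f,s)\in F\oplus G_\infty\colon f_\infty=\sigma(s)\}.
\]
We embed $\cK$ in it by $\kappa\mapsto(0,\kappa)$, and $G$ by
$\gamma\mapsto(\sigma\gamma,\gamma)$. For $q=p^j$ with $1\leq j<\nu_p$, we
claim that
\begin{equation}\label{eq:pure}
L_\cK\cap(q\cX+G)\subset q\cK.
\end{equation}

Since $q$ is invertible on the other primary parts of $\cK$, it suffices to
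treat $\kappa\in L_\cK\cap G_{p,\infty}$. Write
$(0,\kappa)=q(f,s)+(\sigma\gamma,\gamma)$. The component $\gamma_p$ is
congruent to $\kappa$ modulo $q$, so $\gamma_p\in qG_p$ by Lemma
\ref{lem:dual} (1). Absorbing it into $(f,s)$, we may assume that
$\gamma_p=0$. Multiplication by $C/p^{\nu_p}$ now gives
\[
(0,\kappa')=q(f',s'),\qquad
\kappa':=(C/p^{\nu_p})\kappa\in x^ML_G,\qquad s'\in G_{p,\infty}.
\]
In particular $f'\in F[q]$.

Using the basis $w^bp^it_\alpha$, write $s'=s_0+s_1$ in $G_{p,\infty}$ with
$qs_0=0$ and $s_1\in x^ML_G$. By (b) we have $\sigma(G_\infty[q])=\Phi_j$,
and by \eqref{eq:Lstar} we have $\sigma(s_1)\in L_p$. Thus
$f'_\infty\in L_p+\Phi_j$, and (a) gives $f'_\infty\in\Phi_j$. Hence
$s'\in G_\infty[q]+\cK$ and $\kappa'\in q\cK$. As $C/p^{\nu_p}$ acts
invertibly on the $p$-primary part, \eqref{eq:pure} follows.

\Step{4}{An extension of $F$}
For $\alpha$ of level at least two, define a functional on $\cK$ by
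$\lambda^0_\alpha(\sum a_\beta\kappa_\beta):=\langle a_\alpha\rangle$. It
vanishes on $q_\alpha\cK$. By \eqref{eq:pure}, there is a $k$-linear
functional $\lambda_\alpha$ on $\cX$ which agrees with $\lambda^0_\alpha$ on
$L_\cK$ and vanishes on $q_\alpha\cX+G$. By Lemma \ref{lem:dual} (2), there
is a unique $\bK[y]$-linear map $\Theta\colon\cK\to\cK$ with
$\lambda_\alpha|_\cK=\lambda_\alpha^0\circ\Theta$ for all $\alpha$, and it
satisfies $(\Theta-1)L_\cK\subset zL_\cK$. So $\Theta$ is an automorphism
preserving $L_\cK$.

Define
\[
\theta\colon\cX\to\prod_\alpha\operatorname{Hom}_k(R/q_\alpha,k),\qquad
\theta(\xi)_\alpha(a):=\lambda_\alpha(a\xi).
\]
Its kernel $\widetilde F$ is an $R$-submodule containing $G$. By Lemma
\ref{lem:dual} (3), the restriction of $\theta$ to $L_\cK$ is surjective, and
\[
\widetilde F\cap\cK=\Theta^{-1}(G'),\qquad
G':=\bigoplus_\alpha z^{e-2}R\kappa_\alpha.
\]
In particular $\widetilde F\to F$ is surjective.

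By Definition \ref{def:model} (1), $\cX$ is a $\Gamma$-module. Put
\[
\widehat F:=\Gamma\widetilde F,\qquad Z:=\widehat F/\Gamma G.
\]
Since $h\widehat F\subset\widetilde F$, the kernel of $\widehat F\to F$ lies
between $\Theta^{-1}G'$ and $h^{-1}\Theta^{-1}G'$. Hence $\widehat F$ is
finitely generated, and the second projection identifies
$\widehat F_\infty$ with $G_\infty$. It follows that $Z$ is a finite
dimensional $\Gamma$-module.

\Step{5}{Comparison}
Consider the two maps
\[
H^0(F,L^*)\longleftarrow H^0(\widehat F,L_G)\longrightarrow Z.
\]
They are induced by $\Gamma$-linear maps, and $x_iL_G\subset x^{2M}L_G$ by
Definition \ref{def:model} (4). So they commute with the generators up to
rank $2M^2d$.

The left map is surjective. Indeed, any $f\in H^0(F,L^*)$ lifts to
$(f,s)\in\cX$ with $s\in L_G$, and we can correct this lift by an element of
$L_\cK$ to make $\theta$ vanish. Its kernel embeds by $h\Theta$ in
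$G'\cap x^ML_\cK$, which has dimension at most $2M\dim\cK$.

The cokernel of the right map has dimension at most
$\dim_kG_\infty/(G+L_G)$, which is at most $M^{O(1)}d$ by Lemma
\ref{lem:dual} (1). Its kernel is a subspace of $\Gamma G$ meeting $G$
trivially, because $G\cap L_G=0$. So it has dimension at most
$\dim\Gamma G/G\leq Md$.

Both maps are thus $M^{O(1)}d$-equivalences. By \eqref{eq:Lp} and
\eqref{eq:Lstar}, the tuples $H^0(F,L^*)$ and $H^0(F,L)$ are also
$M^{O(1)}d$-equivalent. Lemma \ref{lem:equiv} completes the proof. \qed

\section{Rank stability on surfaces}\label{sec:surf}

\subsection{Statement of the theorem}
Consider the condition
\begin{equation}\label{eq:star}
\edim\Lambda_\fp\leq1\quad\text{for every prime $\fp$ with }
\dim\Lambda/\fp=1.\tag{$*$}
\end{equation}
It implies that $\dim\Lambda\leq2$ and that the nilradical is supported in
dimension at most one. If $\Lambda$ is reduced, it says exactly that
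$\dim\Lambda\leq2$ and the singular locus is finite.

\begin{thm}\label{thm:upper}
If $\Lambda$ satisfies \eqref{eq:star}, then it is polynomially stable. If in
addition $\dim\Lambda\leq1$, then it is linearly stable.
\end{thm}

For the rest of this section assume \eqref{eq:star}. Choose linear forms
$x,y_0$ such that $\bigoplus_t\Lambda_t/\Lambda_{t-1}$ is a finite module
over the polynomial ring $k[x,y_0]$. Let $(V,A)$ be a tuple of dimension $n$
and defect $r\geq1$.

\subsection{The kernel of a polynomial}
Let $0\neq g\in k[x,y_0]$ have degree at most $D$, where $D\geq2$. For
$t\geq D$ put $U_t:=\{v\in S_t\colon gv=0\}$. The $A_i$ map $U_{t+1}$ to
$U_t$, and we make $U_t$ a tuple by extending them arbitrarily.

\begin{prop}\label{prop:thin}
There is $t_0=O(D)$, independent of $g$, such that for $t\geq t_0$ the tuple
$U_t$ is $r\,t^{O(1)}$-equivalent to a $\Lambda$-module.
\end{prop}
\begin{proof}
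We may assume that $g$ is non-constant and, after a linear change of
$(x,y_0)$, monic in $y_0$. Then there is $c=O(D)$ with $c\geq D$ such that
\begin{equation}\label{eq:reduce}
\Lambda_{s+1}=x\Lambda_s+\Lambda_s+g\Lambda_{s+1-\deg g}\qquad(s\geq c).
\end{equation}
Put $\Gamma:=\Lambda/(g)$, $c':=\max_j\deg f_j$ and $t_0:=c+c'$ (with $c'=1$
if there are no relations).

\Step{1}{$\Gamma$ has a plane model of size $D^{O(1)}$}
By \eqref{eq:star}, $\Gamma\otimes k(x)$ is a product of Artinian local rings
of embedding dimension at most one. So it is generated over $k(x)$ by a
general linear form $y$. The element $y$ is integral over $k[x]$, and $zy$ is
integral over $\fo$ by \eqref{eq:reduce}. Hence its minimal polynomial $C$
lies in $R$ and is monic in our sense.

Reduce a fixed finite presentation of the $k[x,y_0]$-module $\Lambda$ modulo
$g$. This presents $\Gamma$ over $k[x]$ by a matrix of size $O(D)$ with
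entries of degree $O(D)$. Multiplication by $x_i$ lifts to a matrix of the
same kind. By the Cayley--Hamilton theorem, $\im R$ is generated over $k[x]$
by $O(D)$ powers of $y$, whose coordinates have degree $O(D^2)$.

The length of the torsion of a cokernel is bounded by the degree of a
non-zero minor of maximal order. So the torsion of $\Gamma$ and the module
$\Gamma/\im R$ have length at most $D^{O(1)}$. We take for $h$ the product of
their characteristic polynomials. Cramer's rule bounds the $a_{il}$.

\Step{2}{Construction of a module}
For $\tau\geq t_0$, equations \eqref{eq:next} and \eqref{eq:reduce} show that
\begin{equation}\label{eq:inj}
v\in U_{\tau+1}\ \text{ and }\ xv\in U_{\tau+1}
\quad\Longrightarrow\quad v\in U_{\tau+2}.
\end{equation}
For $\tau=t,t+1$, choose a complement $N_\tau$ of $U_{\tau+1}$ in $U_\tau$.
By \eqref{eq:inj}, we can arrange that $x$ maps $N_{t+1}$ injectively into
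$N_t$. Define a $k[x]$-module
\[
F_\tau:=\frac{k[x]\otimes U_\tau}
{(x\otimes v-1\otimes xv\colon v\in U_{\tau+1})}
=U_\tau\oplus\bigoplus_{i\geq1}x^iN_\tau.
\]
Let $L_\tau\subset F_{\tau,\infty}$ be the $\fo$-span of $U_\tau$. The
relations read $v=z\cdot(xv)$, so a basis of $N_\tau$ is an $\fo$-basis of
$L_\tau$, and $H^0(F_\tau,L_\tau)=U_\tau$. By the choice of the complements,
$F_{t+1}\to F_t$ is injective and
\[
F_{t+1,\infty}\cap zL_t=L_{t+1}.
\]
Each $A_i$ induces a $k[x]$-linear map $F_{t+1}\to F_t$ taking $L_{t+1}$
into $L_t$.

Put $t':=t+c+c'+1$, and let $F\subset F_{t+1}$ be the $k[x]$-submodule
generated by $\Lambda_cU_{t'}$. By \eqref{eq:reduce}, the $A_i$ preserve $F$.
The relations $f_j$ hold on these generators, hence on $F$. So $F$ is a
$\Lambda$-module generated by $U_{t'}$, and it is killed by $g$. The lattice
$L:=F_\infty\cap L_t$ satisfies $zL\subset L_{t+1}$, whence
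$x_iL\subset xL$. Finally,
\[
U_{t'}\subset H^0(F,L)\subset U_t,\qquad\dim F_\infty\leq\dim U_t/U_{t+1},
\]
and the tuple structures on $H^0(F,L)$ and $U_t$ agree on $U_{t'+1}$. The
proposition follows from \eqref{eq:codim} and Theorem \ref{thm:curve}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:upper}}
If $\dim\Lambda\leq1$, fix $g\neq0$ vanishing in $\Lambda$, and take
$t=t_0$. Then $U_t=S_t$ has codimension $O(r)$. Proposition \ref{prop:thin}
and Lemma \ref{lem:equiv} give $\dist(A)=O(r)$.

In general, fix $0\neq g_0\in k[x,y_0]$ killing the nilradical of $\Lambda$.
Let $T\geq2$ be an integer, and put
\[
D:=T(T+\deg g_0),\qquad t:=t_0,\qquad S:=S_{t+T+\deg g_0},\qquad
a:=\lceil2n/T^2\rceil.
\]
Let $P\subset k[x,y_0]$ be the space of polynomials of degree at most $T$.
Lemma \ref{lem:flanders} gives $u_1,\dots,u_a\in S$ and $0\neq g_1\in P$ with
$g_1S\subset\sum_lPu_l$. The dimensions of $(g_0g_1)^iS$ do not increase for
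$0\leq i\leq T$. So we can choose $i<T$ such that $g:=(g_0g_1)^i$ satisfies
\begin{equation}\label{eq:fit}
\dim gS-\dim gg_0g_1S\leq n/T.
\end{equation}
Let $U_t$ be the kernel of $g$ on $S_t$.

Let $Q^-\subset Q\subset\Lambda_{\mathrm{red}}^{\oplus a}$ be the images of
$\Lambda_{T-1}^{\oplus a}$ and $\Lambda_T^{\oplus a}$. As
$\dim\Lambda\leq2$, we have $\dim Q/Q^-=O(aT)=O(n/T+T)$. By the choice of
$g_0$, the map
\[
\phi\colon Q\to S_t,\qquad(\lambda_l)\mapsto\sum_l\lambda_lg_0u_l
\]
is well defined, and it commutes with the generators on $Q^-$. Its image
contains $g_0g_1S$. Since $S_t/U_t\cong gS_t$, inequality \eqref{eq:fit}
gives
\begin{equation}\label{eq:span}
\codim(U_t+\phi(Q))\leq n/T+\codim S.
\end{equation}

Evaluations of coordinates at closed points separate the elements of
$\Lambda_{\mathrm{red}}^{\oplus a}$. So for any finite dimensional subspace,
there is a $\Lambda$-linear map from $\Lambda_{\mathrm{red}}^{\oplus a}$ to a
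sum of simple modules which is bijective on that subspace. Apply this first
to $\phi^{-1}(U_t)$, and let $Q_1$ be the intersection of $Q$ with the kernel
of the resulting map. Then
\[
Q=\phi^{-1}(U_t)\oplus Q_1,\qquad x_i(Q_1\cap Q^-)\subset Q_1.
\]
Apply it next to $Q_1$, which identifies $Q_1$ with a $\Lambda$-module $Z_1$.
The composite $Z_1\cong Q_1\to V$ commutes with the generators on
$Q_1\cap Q^-$.

By \eqref{eq:codim} and \eqref{eq:span}, the injection $U_t\oplus Z_1\to V$
is an $O(n/T+rT^{O(1)})$-equivalence. Proposition \ref{prop:thin} and Lemma
\ref{lem:equiv} now give
\[
\dist(A)=O(n/T+rT^b)
\]
with $b$ depending only on $\Lambda$. If $r\leq\eps n$, take $T$ of order
$\eps^{-1/(b+1)}$. This yields $\rho_\Lambda(\eps)=O(\eps^{1/(b+1)})$. \qed

\begin{ex}
Every reduced affine curve is linearly stable, and so is every plane curve,
whatever its multiplicities. Every normal affine surface is polynomially
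stable, as is the union of two planes meeting at a point.
\end{ex}

\section{Failure of polynomial stability}\label{sec:log}

\begin{defin}\label{def:exc}
A local $k$-algebra with residue field $K$ is \emph{exceptional} if it is
isomorphic to $K[a,b]/(a,b)^2$ or to $K[a,b]/(ab,a^2-cb^2)$ with
$c\in K^\times$.
\end{defin}

\begin{thm}\label{thm:log}
Suppose that there is a prime $\fp$ with $\dim\Lambda/\fp=1$ such that
$\edim\Lambda_\fp\geq2$ and $\Lambda_\fp$ is not exceptional. Then
$\rho_\Lambda(\eps)\geq c/\log(1/\eps)$ for some $c>0$ and all small
$\eps>0$.
\end{thm}

Exceptional rings are not reduced. So Theorem \ref{thm:main} follows from
Theorems \ref{thm:upper} and \ref{thm:log}.

\subsection{The obstruction}
For endomorphisms $e_0,e_1,e_2,\xi$ of a finite dimensional space, put
\begin{align*}
\eta:={}&\rk e_0-\rk e_1-\rk e_2\\
&-\dim\frac{\xi e_0(\ker e_1)+\im e_2}{\im e_2}
-\dim\frac{(\xi-1)e_0(\ker e_2)+\im e_1}{\im e_1}.
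\end{align*}

\begin{lem}\label{lem:eta}
Changing the four operators by rank at most $\delta$ changes $\eta$ by
$O(\delta)$. If they commute, then $\eta\leq0$.
\end{lem}
\begin{proof}
Each term is a linear combination of ranks of fixed block matrices in the
operators, which proves the first claim. For the second, note that $\eta$ is
additive on direct sums. So we may assume that $\xi$ or $\xi-1$ is
invertible, and by symmetry that $\xi$ is. Then
$\rk e_0\leq\rk e_1+\dim\xi e_0(\ker e_1)$, and the claim follows.
\end{proof}

\subsection{The approximate representations}
Put $\Gamma_0:=k[u,v]/(uv,v^2,u^3)$. Let $B$ be the coordinate ring of a
smooth connected affine curve, and let $P\neq Q$ be points on it.

\begin{prop}\label{prop:model}
For $N=2^l$ with $l\geq1$, there is a tuple $V$ for $B\otimes\Gamma_0$ of
defect $O(1)$ and dimension $5lN$ with the following properties. Both $B$ and
$\Gamma_0$ act exactly, and
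\[
\dim V-\rk u-\rk v=N,\qquad
\fm_P\ker u\subset\im v,\qquad\fm_Q\ker v\subset\im u.
\]
\end{prop}
\begin{proof}
For $0\leq i\leq l$ let $W_i:=(B/\fm_P^{N/2^i})^{\oplus2^i}$. For $i<l$ there
is an exact sequence of $B$-modules
\[
0\to W_i'\to W_i\to W_i''\to0,\qquad W_{i+1}\cong W_i'\oplus W_i'',
\]
with $\dim W_i''=N/2$. Let $\overline W_i$ be a second copy of $W_i$, and put
\[
V_P:=\bigoplus_{i<l}(W_i\oplus\overline W_i\oplus W_i'').
\]
Let $u$ act by the identity $W_i\to\overline W_i$ and the projection
$\overline W_i\to W_i''$. For $i+1<l$, let $v$ map $W_{i+1}$ isomorphically
onto $W_i'\oplus W_i''\subset\overline W_i\oplus W_i''$. On the other
summands they act by zero. This makes $V_P$ a $B\otimes\Gamma_0$-module with
\[
\ker u/\im v\cong W_l,\qquad\ker v=W_0\oplus\im u.
\]
Note that $W_l$ is killed by $\fm_P$.

Let $V_Q$ be the $k$-dual of the same construction at $Q$. In $V_Q$, the
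module $\ker v/\im u$ is killed by $\fm_Q$, and $\ker u=W^*\oplus\im v$. Here
$W^*\cong B/\fm_Q^N$ is dual to the summand $W_0$, and it is killed by both
$u$ and $v$.

On the smooth completion of the curve, of genus $g$, take a general line
bundle $\mathcal L$ of degree $N+g-1$. Then $\mathcal L(-NP)$ and
$\mathcal L(-NQ)$ have no cohomology. Hence restriction of sections gives a
linear isomorphism
\[
J\colon W_0\cong H^0(\mathcal L)\cong W^*.
\]
If $f\in B$ has polar divisor $\Delta$, then $Jf=fJ$ on
$H^0(\mathcal L(-\Delta))$. So $\rk(Jf-fJ)\leq\deg\Delta$, independently
of $N$.

Put $V:=V_P\oplus V_Q$, and add $J$ to $v$. The relations of $\Gamma_0$ still
hold, and the defect is bounded. The map $J$ removes $W_0$ from $\ker v$ and
adds $W^*$ to $\im v$, which gives the stated properties.
\end{proof}

\subsection{Proof of Theorem \ref{thm:log}}
Let $\fm$ and $K$ be the maximal ideal and the residue field of
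$\Lambda_\fp$. Choose a coefficient field of $\Lambda_\fp/\fm^3$ containing
$k$. We first observe that $\Lambda_\fp$ surjects onto one of the following
rings:
\begin{enumerate}
\item $K\otimes\Gamma_0$;
\item $K[e_0,e_1,e_2]/(e_0,e_1,e_2)^2$;
\item $K[a,b]/(a^2-Db^2,(a,b)^3)$, where $D\in K$ is not a square.
\end{enumerate}
If $\edim\Lambda_\fp\geq3$ we get (2), so let the embedding dimension be two.
If $\dim\fm^2/\fm^3\geq2$, there is a quotient $K[a,b]/(q,(a,b)^3)$ with $q$
a non-zero quadratic form. This gives (1) if $q$ has a linear factor, and (3)
if not. If $\dim\fm^2/\fm^3\leq1$, multiplication is a symmetric form on
$\fm/\fm^2$. Rank one gives (1). Rank zero or two forces $\fm^3=0$ and makes
$\Lambda_\fp$ exceptional.

In each case we construct tuples for $\Lambda$ with defect $O(1)$, dimension
of order $N\log N$, and distance at least $cN-O(1)$. Taking the least
$N=2^l\geq1/\eps$ then proves the theorem.

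\smallskip\noindent\textsc{Case 1.}
Choose $B$ with fraction field $K$ such that $\Lambda$ maps to
$B\otimes\Gamma_0$. After clearing denominators and localizing $B$, there are
$e_1,e_2\in\Lambda$ mapping to unit multiples of $u,v$. Choose $P,Q$ with
distinct images in $\Spec\Lambda$, and $\xi\in\Lambda$ with $\xi(P)=0$ and
$\xi(Q)=1$. Put $e_0:=1$, and pull back the tuple of Proposition
\ref{prop:model} to $\Lambda$.

The unit factors change kernels and images only by bounded dimension. Both
$u$ and $v$ map $\ker u$ into $\im v$ and $\ker v$ into $\im u$, so the
nilpotent part of $\xi$ changes $\eta$ by a bounded amount. Hence
$\eta=N-O(1)$, and Lemma \ref{lem:eta} bounds the distance from below.

\smallskip\noindent\textsc{Case 2.}
Let $B$ act diagonally on $V\oplus V$, and let $e_0,e_1,e_2$ map the first
summand to the second by $1,u,v$. Pulling back and choosing $\xi$ as before,
we again get $\eta=N-O(1)$.

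\smallskip\noindent\textsc{Case 3.}
Rescaling $b$, we may assume that $D$ is the residue of some
$\widetilde D\in\Lambda$. Take $B$ with fraction field $K(\sqrt D)$,
localized as often as needed. The assignment
\[
a\mapsto\frac{u+v}2,\qquad b\mapsto\frac{u-v}{2\sqrt D}
\]
defines $\phi\colon\Lambda\to B\otimes\Gamma_0$. We pull back $V$ along
$\phi$, with $P,Q$ having distinct images in $\Spec\Lambda$.

In the ring (3) we have $\widetilde D=D\omega^2$ with $\omega\equiv1$ modulo
$(a,b)$. So $\phi$ has two extensions $\phi_\pm$ to
$\Lambda':=\Lambda[s]/(s^2-\widetilde D)$, sending $s/\omega$ to
$\pm\sqrt D$. Clearing denominators in $a\pm(s/\omega)b$ gives
$e_1,e_2\in\Lambda'$. Up to units, their images are $(u,v)$ under $\phi_+$
and $(v,u)$ under $\phi_-$. The maps $\phi_\pm$ define four distinct points
$P_\pm,Q_\pm$ of $\Spec\Lambda'$. Choose $\xi\in\Lambda'$ with
\[
\xi(P_+)=\xi(Q_-)=0,\qquad\xi(Q_+)=\xi(P_-)=1.
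\]
The regular representation $\Lambda'\to M_2(\Lambda)$ turns $1,e_1,e_2,\xi$
into operators on $V\oplus V$. Its composite with $\phi$ is conjugate to
$\phi_+\oplus\phi_-$, so $\eta=2N-O(1)$. For an exact $\Lambda$-module these
four operators commute. Lemma \ref{lem:eta} again gives the bound. \qed

\begin{ex}
For three commuting matrices, the additional equation $XY=Z^2$ gives a
polynomially stable system. The equations $XY=0$ and $X^2=Y^2Z$ do not.
\end{ex}

\section{Failure of linear stability}\label{sec:gap}

Together with Theorem \ref{thm:upper}, the next result proves Theorem
\ref{thm:linear}.

\begin{thm}\label{thm:gap}
Suppose that $\dim\Lambda\geq2$, or that \eqref{eq:star} fails. Then
$\rho_\Lambda(\eps)\geq c\,\eps^{1/3}$ for some $c>0$ and all small $\eps>0$.
\end{thm}

\subsection{Matrices with a commutator of rank one}
For $l\geq4$ put
\[
Z:=\bigoplus_{j=1}^lk[x]/(x^{jl}),\qquad
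Z':=\bigoplus_{j=1}^lk[x]/((x-1)^{jl}).
\]
On $Z$, let $y$ map the $j$-th summand to the next by multiplication by
$x^l$. On $Z'$, let it map the $j$-th summand to the previous one by
projection. It is zero where there is no such summand. On $V:=Z\oplus Z'$,
let $X$ be multiplication by $x$. Let $Y$ be the sum of $y$ and the map from
the last summand of $Z$ to that of $Z'$ which is the identity on polynomials
of degree less than $l^2$. Then
\[
\dim V=l^2(l+1),\qquad\rk[X,Y]\leq1,\qquad\dim V/YV=l^2.
\]
The projection $\pi\colon V\to Z$ intertwines $(X,Y)$ with $(x,y)$ and
induces $V/YV\cong Z/yZ$. The transposed pair $(X^t-1,Y^t)$ has the same
property, with the projection onto $(Z')^*\cong Z$.

Fix $\mu\geq1$, and replace these objects by direct sums of $\mu$ copies. On
$W:=V\oplus V$, let $\xi:=X\oplus X$, and let $a,b$ map the first summand to
the second by $1,Y$.

\begin{prop}\label{prop:far}
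Let $(\xi',a',b')$ be commuting operators on $W$ which differ from
$(\xi,a,b)$ by rank at most $\delta$. Then $\delta\geq cl^2$ for large $l$,
where $c>0$ depends only on $\mu$.
\end{prop}
\begin{proof}
Let $E$ be a direct summand of $(W,\xi',a',b')$ on which $\xi'$ is
invertible. We claim that
\begin{equation}\label{eq:quarter}
\rk a'|_E-\rk b'|_E\leq\mu l^2/4+O(\delta+l).
\end{equation}

Let $v\colon Z\to Z$ map the $j$-th summand to the next by the inclusion of
polynomials of degree less than $jl$. Then $vy=yv$ and
$\rk(vx^l-y)\leq\mu l^2$, and the map induced by $v$ on $Z/yZ$ has kernel of
dimension $\mu l$. Let $\psi_1,\psi_2\colon E\to Z$ be the two projections to
$V$ followed by $\pi$, and put
\[
\phi_i:=v\psi_i-y\psi_i\xi'^{-l},\qquad S:=\im\phi_1.
\]
Multiplying by $\xi'^{\,l}$ shows that $\dim S\leq l\delta+\mu l^2$.

Since $a'$ and $b'$ commute with $\xi'^{-l}$, the maps $\phi_2a'-\phi_1$ and
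$\phi_2b'-y\phi_1$ have rank $O(\delta)$. Also $bW\subset aW$, so $a'E$ has
codimension $O(\delta)$ in $a'E+b'E$. It follows that
$\dim(S+yS)/S=O(\delta)$.

Let $\sigma$ be the dimension of the image of $S$ in $Z/yZ$. The map
$y^j\colon Z/yZ\to y^jZ/y^{j+1}Z$ has kernel of dimension $\mu jl$. Therefore,
for $i=\lfloor l/4\rfloor$,
\[
i(\sigma-\mu il)\leq\dim(S+yS+\dots+y^{i-1}S)\leq l\delta+\mu l^2+O(i\delta).
\]
This gives $\sigma\leq\mu l^2/4+O(\delta+l)$. As $\phi_1\equiv v\psi_1$
modulo $yZ$, the image of $\psi_1(E)$ in $Z/yZ$ has dimension at most
$\sigma+\mu l$. That image is isomorphic to $(aE+bW)/bW$. Its dimension
differs by $O(\delta)$ from that of $(a'E+b'W)/b'W\cong(a'E+b'E)/b'E$, which
proves \eqref{eq:quarter}.

Now write $W=E\oplus E_0$, with $\xi'$ invertible on $E$ and nilpotent on
$E_0$. Then $\xi'-1$ is invertible on $E_0$. Applying the same argument to
the transposes shows that \eqref{eq:quarter} holds for $E_0$ too. Adding the
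two inequalities and using $\rk a-\rk b=\mu l^2$, we get
$\mu l^2/2\leq O(\delta+l)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:gap}}
It suffices to find tuples for $\Lambda$ with defect $O(1)$, dimension of
order $l^3$, and distance at least $cl^2$.

Suppose that $\dim\Lambda\geq2$. Take a two dimensional quotient domain
$\overline\Lambda$, finite over $k[x,y]$ for some $x,y\in\Lambda$. The
$\Lambda$-module $\operatorname{Hom}_{k[x,y]}(\overline\Lambda,k[x,y])$ is
reflexive over $k[x,y]$, hence projective, hence free. This gives a
homomorphism $\Lambda\to M_\mu(k[x,y])$ under which $x,y$ are scalar
matrices. Substituting the pair $(X,Y)$ gives a tuple of bounded defect in
which $x,y$ act, up to bounded rank, as $\mu$ copies of that pair. An exact
solution at distance $\delta$ yields a commuting pair at distance
$O(\delta+1)$, and so a commuting triple at distance $O(\delta+1)$ from
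$(\xi,a,b)$. Proposition \ref{prop:far} applies.

Suppose that \eqref{eq:star} fails at $\fp$, with residue field $K$. Choose
$\xi\in\Lambda$ which is non-constant modulo $\fp$. Then $K$ is finite and
separable over $k(\xi)$, so $\Lambda_\fp/\fm^2$ has a coefficient field
containing $\xi$. Thus $\Lambda_\fp$ surjects onto $K[a,b]/(a,b)^2$, with
$a,b$ coming from $\Lambda$. A basis of $K$ over $k(\xi)$ gives
\[
\Lambda\to M_\mu\bigl(k[\xi,g^{-1}][a,b]/(a,b)^2\bigr)
\]
for some $0\neq g\in k[\xi]$, under which $\xi,a,b$ are scalar matrices.
After an affine change of $\xi$, we have $g(0)g(1)\neq0$, so $g(X)$ is
invertible. Substituting one copy of the triple constructed above gives a
tuple of bounded defect, and Proposition \ref{prop:far} applies again. \qed

\begin{thebibliography}{BBG24}

\bibitem[AP15]{AP15}
G.~Arzhantseva and L.~P\u{a}unescu.
Almost commuting permutations are near commuting permutations.
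\emph{J. Funct. Anal.}, 269:745--757, 2015.

\bibitem[AP17]{AP17}
G.~Arzhantseva and L.~P\u{a}unescu.
Linear sofic groups and algebras.
\emph{Trans. Amer. Math. Soc.}, 369:2285--2310, 2017.

\bibitem[BBG24]{BBG24}
T.~Bauer, G.~Blachar, and B.~Greenfeld.
Rank-stability of polynomial equations. Preprint, 2024.

\bibitem[BM21]{BM21}
O.~Becker and J.~Mosheiff.
Abelian groups are polynomially stable.
\emph{Int. Math. Res. Not.}, 2021(20):15574--15632, 2021.

\bibitem[EG21]{EG21}
G.~Elek and \L.~Grabowski.
Almost commuting matrices with respect to the rank metric.
\emph{Groups Geom. Dyn.}, 15:1059--1083, 2021.

\bibitem[Fla62]{Fla62}
H.~Flanders.
On spaces of linear transformations with bounded rank.
\emph{J. London Math. Soc.}, 37:10--16, 1962.

\bibitem[GP68]{GP68}
I.~M. Gelfand and V.~A. Ponomarev.
Indecomposable representations of the Lorentz group.
\emph{Russian Math. Surveys}, 23(2):1--58, 1968.

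\bibitem[Lin97]{Lin97}
H.~Lin.
Almost commuting selfadjoint matrices and applications.
\emph{Fields Inst. Commun.}, 13:193--233, 1997.

\bibitem[Tat68]{Tat68}
J.~Tate.
Residues of differentials on curves.
\emph{Ann. Sci. \'Ecole Norm. Sup. (4)}, 1:149--159, 1968.

\bibitem[Voi83]{Voi83}
D.~Voiculescu.
Asymptotically commuting finite rank unitary operators without commuting
approximants.
\emph{Acta Sci. Math. (Szeged)}, 45:429--431, 1983.

\bibitem[War69]{War69}
R.~B. Warfield, Jr.
Purity and algebraic compactness for modules.
\emph{Pacific J. Math.}, 28:699--719, 1969.

\end{thebibliography}
\end{document}
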